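\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Expanding actions: short proofs]{Expanding actions: short proofs of robust minimality and ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barrientos, Fakhari, Malicet and Sarizadeh showed that expansion makes a
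minimal semigroup action on a compact manifold robustly minimal, and also
Lebesgue-ergodic when the maps are $C^{1+\alpha}$ and conformal. We give
short, self-contained proofs of both statements. Ergodicity comes from one
integral inequality, without density points or estimates along long
compositions. The argument does not need conformality, so it yields robust
ergodicity in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

An action is minimal when it has no non-trivial closed invariant set, and
ergodic when it has no invariant set of intermediate measure. For
diffeomorphisms of a compact manifold the natural reference measure is the
Lebesgue measure, even if it is not preserved. This leads to an old problem:
\begin{center}
\emph{What must be added to minimality to obtain Lebesgue-ergodicity?}
\end{center}
For a single $C^2$ diffeomorphism of the circle nothing is needed, by a
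theorem of Katok and Herman (see~\cite{KH}). On the other hand, there are
minimal non-ergodic diffeomorphisms of class $C^1$ on the circle~\cite{OR},
and analytic ones on the torus~\cite{F}. For groups of $C^{1+\alpha}$ circle
diffeomorphisms it is enough to add local expansion. This was proved by
Navas~\cite{N} with a strategy of Sullivan (see~\cite{SS,DKN}). Barrientos,
Fakhari, Malicet and Sarizadeh~\cite{BFMS} formulated the hypothesis for
semigroups in any dimension as follows.

\begin{definition}
Let $\Gamma$ be a semigroup of $C^1$ diffeomorphisms of a compact Riemannian
manifold $M$, and write $m(T)=\|T^{-1}\|^{-1}$. The action is called
\emph{expanding} when each $z\in M$ satisfies $m(Dg^{-1}(z))>1$ for some
$g\in\Gamma$.
\end{definition}

We keep their terminology. A set $A\subset M$ is \emph{invariant} if
$g(A)\subset A$ for all $g\in\Gamma$. The action is \emph{minimal} if
$\emptyset$ and $M$ are the only closed invariant sets, or equivalently if all
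orbits are dense. A property of a finitely generated action is
\emph{$C^1$-robust} if it holds for all tuples of generators in a
$C^1$-neighborhood of the given one. The first main result of~\cite{BFMS} is
the following.

\begin{maintheorem}\label{thmA}
If a finitely generated semigroup of $C^1$ diffeomorphisms of $M$ is expanding
and minimal, then both properties are $C^1$-robust. Moreover, an arbitrary
expanding minimal semigroup of $C^1$ diffeomorphisms of $M$ has a finite subset
that generates a $C^1$-robustly expanding and minimal action.
\end{maintheorem}

The mechanism is that local contractions improve the $\varepsilon$-density of
an invariant set. We take this idea from~\cite{BFMS}, where it is credited
to~\cite[Lemma~10.2]{BBD}. Our simplification here is modest: we apply it only
once, at a point farthest from the invariant set. This removes the finite
covers, the Lebesgue number and the induction.

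Let $\lambda$ be the normalized Lebesgue measure of $M$. The action is
\emph{ergodic} if $\lambda(A)\in\{0,1\}$ for every measurable invariant set
$A$. The second main result of~\cite{BFMS} is the next theorem under the
additional assumption that all the maps are conformal.

\begin{maintheorem}\label{thmB}
Let $\Gamma$ be a semigroup of $C^{1+\alpha}$ diffeomorphisms of $M$, where
$0<\alpha\le 1$. If its action is expanding and minimal, then it is ergodic.
\end{maintheorem}

The proofs that follow Sullivan's strategy start with a small ball around a
Lebesgue density point. They expand it along a suitable itinerary until it has
a definite size, bound the distortion of the resulting composition, check that
the image is still roughly round, and extract a limit ball. Roundness is
automatic on the circle and comes from conformality in~\cite{BFMS}; see
also~\cite{DK} for conformal actions. Fakhari, Nassiri and
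Rajabzadeh~\cite{FNR} obtained roundness, and hence ergodicity, for
non-conformal groups under an extra hypothesis on the derivatives that provides
quasi-conformal itineraries. Other notions of expansion are studied
in~\cite{BF,EGZ} and, for volume preserving maps, in~\cite{DDZ}. To our
knowledge, Theorem~\ref{thmB} is new in the generality stated above.

Our proof follows no orbit and no ball. Given an invariant set $A$ of positive
measure, we consider the best constant $K(r)$ in the inequality
\[
 \int_M\varphi\,d\lambda\le K(r)\int_A\Big(\sup_{B(x,r)}\varphi\Big)\,d\lambda(x),
 \qquad \varphi\ge0 .
\]
Minimality makes $K(r)$ finite. Expansion and one change of variables give
$K(\theta r)\le(1+Cr^\alpha)K(r)$ for a fixed $\theta<1$. Hence the constant
stays bounded along a sequence $r\to0$, and this forces $\lambda(A)=1$. All
that remains of the classical distortion argument is the convergence of a
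geometric series. Since $\varphi$ is arbitrary, there is no shape to control.

The ingredients have well-known relatives. The change of variables is the one
defining the transfer operator of a random map with position dependent
probabilities, as in~\cite{BG}. Estimate~\eqref{eq:pointwise} below is a
one-sided analogue of the oscillation estimates behind the Lasota--Yorke
inequalities of Keller~\cite{K} and Saussol~\cite{S} for piecewise expanding
maps. Comparing best constants at successive scales is a standard device in
harmonic analysis (see for instance~\cite{BB}). A functional analytic approach
to group actions is also mentioned, as something yet to be developed, in the
introduction of~\cite{FNR}. No result from any of these papers is used in the
proofs.

Since Theorem~\ref{thmB} does not require conformality, it applies to the
perturbed actions given by Theorem~\ref{thmA}. This gives at once the following
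statement, which contains the robust ergodicity on the circle obtained
in~\cite{BFMS}, as well as~\cite[Theorem~A]{FNR}.

\begin{maincorollary}\label{corC}
Let $\Gamma$ be an expanding minimal semigroup of $C^{1+\alpha}$
diffeomorphisms of $M$. There are $f_1,\dots,f_k\in\Gamma$ such that any
$C^{1+\alpha}$ diffeomorphisms sufficiently $C^1$-close to $f_1,\dots,f_k$
generate an ergodic semigroup action. If $\Gamma$ is finitely generated, any
finite generating set has this property.
\end{maincorollary}

\medskip
\noindent\textbf{Plan of the paper:}
Section~\ref{s:general} records two elementary facts. Theorem~\ref{thmA} is
proved in Section~\ref{s:min} and Theorem~\ref{thmB} in Section~\ref{s:erg}.
These two sections are independent of each other.

\section{General observations on expanding actions}\label{s:general}

We denote by $d$ the Riemannian distance, truncated at $1$ so that $M$ need not
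be connected, and by $B(x,r)$ the open balls.

First, $m(Dg^{-1}(z))=\|Dg(g^{-1}(z))\|^{-1}$. Thus an action is expanding
exactly when the open sets
\[
 U_g=\{z\in M:\ \|Dg(g^{-1}(z))\|<1\},\qquad g\in\Gamma,
\]
cover $M$.

Second, for $\theta,\rho\in(0,1)$ we have the mean value inequality
\begin{equation}\label{eq:mvi}
 \|Dg\|\le\theta\ \text{ on } B(y,\rho)
 \quad\Longrightarrow\quad
 d(g(x),g(y))\le\theta\,d(x,y)\ \text{ for all } x\in B(y,\rho).
\end{equation}
Indeed, a path from $y$ to $x$ of length $\ell<\rho$ stays in $B(y,\rho)$, so
its image has length at most $\theta\ell$.

\section{Robust minimality of expanding actions}\label{s:min}

Both parts of Theorem~\ref{thmA} are instances of one statement about sequences
of semigroups.

\begin{theorem}\label{thm:seq}
Let $\Gamma,\Gamma_1,\Gamma_2,\dots$ be semigroups of $C^1$ diffeomorphisms of
$M$ such that each $g\in\Gamma$ is the $C^1$-limit of a sequence
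$g_n\in\Gamma_n$. If $\Gamma$ is expanding and minimal, then so is $\Gamma_n$
for all large $n$.
\end{theorem}

\begin{proof}
The hypothesis is inherited by subsequences, to which we pass freely. Given a
convergent sequence $z_n\to z$ in $M$, choose $g\in\Gamma$ with $z\in U_g$ and
put $y_n=g_n^{-1}(z_n)$. Then $y_n\to g^{-1}(z)$, so there are
$\theta,\rho\in(0,1)$ such that
\begin{equation}\label{eq:near}
 \|Dg_n\|\le\theta\ \text{ on } B(y_n,\rho)\qquad\text{for all large } n.
\end{equation}
In particular $z_n\in U_{g_n}$ for large $n$. If infinitely many $\Gamma_n$
were not expanding, a convergent sequence of points $z_n$ at which expansion
fails would contradict this.

Suppose now that infinitely many $\Gamma_n$ have a closed invariant set
$\Lambda_n\neq\emptyset,M$. Let $z_n$ be a point farthest from $\Lambda_n$, put
$\delta_n=d(z_n,\Lambda_n)>0$, and pick $x_n\in\Lambda_n$. We may assume that
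$z_n\to z$ and $x_n\to x$. For each $h\in\Gamma$, with approximations
$h_n\in\Gamma_n$,
\[
 \delta_n\le d(z_n,h_n(x_n))\longrightarrow d(z,h(x)).
\]
The $\Gamma$-orbit of $x$ is dense, so $\delta_n\to0$. Take $g_n$ and $y_n$ as
in~\eqref{eq:near}. By the choice of $z_n$ there is $u_n\in\Lambda_n$ with
$d(y_n,u_n)\le\delta_n$. Since $g_n(u_n)\in\Lambda_n$ and $g_n(y_n)=z_n$,
inequality~\eqref{eq:mvi} gives, for large $n$,
\[
 \delta_n\le d(g_n(y_n),g_n(u_n))\le\theta\delta_n ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If the generators of $\Gamma_n$ converge to those of $\Gamma$, then so does
each word in the generators. Hence Theorem~\ref{thm:seq} gives the first
assertion.

For the second, recall that the $C^1$ topology is separable and metrizable, and
take a sequence $f_1,f_2,\dots$ dense in $\Gamma$. If the assertion were false,
then for each $n$ some $1/n$-perturbation of $(f_1,\dots,f_n)$ would generate a
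semigroup $\Gamma_n$ that is not both expanding and minimal. The distance from
any $g\in\Gamma$ to $\Gamma_n$ tends to zero, which contradicts
Theorem~\ref{thm:seq}.
\end{proof}

\section{Ergodicity of expanding minimal actions}\label{s:erg}

\subsection{Proof of Theorem~\ref{thmB}}
All integrals are taken with respect to $\lambda$. For a bounded Borel function
$\varphi\colon M\to[0,\infty)$ and $r>0$, put
\[
 S_r\varphi(x)=\sup_{y\in B(x,r)}\varphi(y).
\]
This function is Borel, because each set $\{S_r\varphi>t\}$ is open. Fix a
measurable $\Gamma$-invariant set $A$ with $\lambda(A)>0$. Let $K(r)$ be the
least constant such that
\begin{equation}\label{eq:K}
 \int_M\varphi\le K(r)\int_A S_r\varphi
 \qquad\text{for all bounded Borel } \varphi\ge0,
\end{equation}
with $K(r)=\infty$ if there is none. Minimality is used only in the next lemma.

\begin{lemma}\label{lem:finite}
If the action is minimal, then $K(r)<\infty$ for every $r>0$.
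\end{lemma}

\begin{proof}
The support of $\lambda|_A$ is closed and non-empty. It is also invariant: if
$x$ lies in it and $V$ is an open neighborhood of $g(x)$, then $A\cap V$
contains $g(A\cap g^{-1}(V))$, which has positive measure. So the support is
$M$.

Cover $M$ by finitely many balls $V_j$ of radius $r/2$, and let
$c=\min_j\lambda(A\cap V_j)>0$. On $V_j$ we have
$S_r\varphi\ge\sup_{V_j}\varphi$. Therefore
\[
 \int_A S_r\varphi\ge c\,\max_j\,\sup_{V_j}\varphi
 =c\,\sup_M\varphi\ge c\int_M\varphi. \qedhere
\]
\end{proof}

Expansion allows us to pass to a smaller scale at a small cost.

\begin{proposition}\label{prop:step}
If the action is expanding and of class $C^{1+\alpha}$, then there are
$\theta,\rho\in(0,1)$ and $C>0$ such that
\[
 K(\theta r)\le(1+Cr^\alpha)\,K(r)\qquad\text{for all } 0<r\le\rho.
\]
\end{proposition}

\begin{proof}
The sets $U_g$ cover $M$, so there are $g_1,\dots,g_k\in\Gamma$ and a smooth
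partition of unity $p_1,\dots,p_k$ with
$\operatorname{supp}p_i\subset U_{g_i}$. Put
\[
 J_i=|\det Dg_i|\qquad\text{and}\qquad w_i=(p_i\circ g_i)\,J_i .
\]
We have $\|Dg_i\|<1$ on the compact set $\operatorname{supp}w_i$. Choose
$\theta,\rho\in(0,1)$ such that, for each $i$, $\|Dg_i\|\le\theta$ on the
$\rho$-neighborhood of this set. Since $w_i$ is $\alpha$-H\"older and $J_i$ is
bounded away from zero, there is $L>0$ such that
\begin{equation}\label{eq:holder}
 w_i(y)\le w_i(x)+L\,d(x,y)^\alpha J_i(x)
 \qquad\text{for all } x,y\in M \text{ and all } i.
\end{equation}

Let $0<r\le\rho$; we may assume $K(r)<\infty$. Given a bounded Borel
$\varphi\ge0$, set $\varphi_i=w_i\cdot(\varphi\circ g_i)$. We claim that for
every $x\in M$,
\begin{equation}\label{eq:pointwise}
 S_r\varphi_i(x)\le
 \big(p_i(g_i(x))+Lr^\alpha\big)\,J_i(x)\,(S_{\theta r}\varphi)(g_i(x)).
\end{equation}
It suffices to bound $\varphi_i(y)$ for $y\in B(x,r)$ with $w_i(y)>0$. For such
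$y$, inequality~\eqref{eq:mvi} gives $d(g_i(x),g_i(y))<\theta r$, and so
$\varphi(g_i(y))\le(S_{\theta r}\varphi)(g_i(x))$. Multiplying this
by~\eqref{eq:holder} proves the claim.

By the change of variables $z=g_i(x)$, we have
$\int_M\varphi_i=\int_M p_i\varphi$. We apply~\eqref{eq:K} to each $\varphi_i$,
then~\eqref{eq:pointwise} with the same change of variables, and finally
$g_i(A)\subset A$ and $\sum_i p_i=1$:
\begin{align*}
 \int_M\varphi=\sum_{i=1}^k\int_M\varphi_i
 &\le K(r)\sum_{i=1}^k\int_A S_r\varphi_i\\
 &\le K(r)\sum_{i=1}^k\int_{g_i(A)}(p_i+Lr^\alpha)\,S_{\theta r}\varphi
 \le K(r)\,(1+kLr^\alpha)\int_A S_{\theta r}\varphi .
\end{align*}
This is the assertion with $C=kL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We must show that $\lambda(A)=1$. Put $r_n=\theta^n\rho$. By
Lemma~\ref{lem:finite} and Proposition~\ref{prop:step}, for every $n$,
\[
 K(r_n)\le K_*:=K(\rho)\prod_{j=0}^{\infty}
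 \big(1+C\rho^\alpha\theta^{j\alpha}\big)<\infty .
\]
Let $F\subset M\setminus A$ be compact and let $F_n$ be its open
$r_n$-neighborhood. The sets $F_n$ decrease to $F$. Taking for $\varphi$ the
indicator function of $F$ in~\eqref{eq:K}, we get
\[
 \lambda(F)\le K_*\,\lambda(A\cap F_n)\longrightarrow K_*\,\lambda(A\cap F)=0 .
\]
By inner regularity, $\lambda(M\setminus A)=0$.
\end{proof}

\subsection{Comments on the hypotheses}

\begin{remark}
The proof is unchanged if $g(A)\subset A$ holds only up to null sets, which is
the convention of~\cite{FNR}. Beyond $C^1$ regularity, it uses only the
H\"older continuity of the finitely many Jacobians $J_1,\dots,J_k$. In
particular, the exponent $\alpha$ may depend on the element of $\Gamma$.
\end{remark}

\begin{example}
Let $G$ be the group generated by an irrational rotation of the circle and a
smooth orientation preserving diffeomorphism $f$ that is not a rotation. It is
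minimal. It is also expanding, since every point can be rotated into an arc
where $f'>1$. Hence the product action of $G\times G$ on the flat torus
$\mathbb{T}^2$ is expanding and minimal. By Corollary~\ref{corC} it is ergodic,
and remains so under $C^1$-small perturbations of class $C^{1+\alpha}$, which
need not preserve the product structure.

This action is not conformal. For the flat metric it also fails the extra
hypothesis of~\cite[Theorem~A]{FNR}, which on a surface requires each tangent
direction to be contracted by some normalized derivative
$|\det Dg|^{-1/2}Dg$. Here these matrices have the form
$\operatorname{diag}(a,a^{-1})$, and none of them shortens the vector $(1,1)$.
\end{example}

\end{document}
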